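\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\M}{\overline M}
\newcommand{\FM}{\overline{\mathcal M}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\tb}{\tilde b}
\newcommand{\e}{\epsilon}
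\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Log minimal model program for $\M_g$: independent coefficients]{Log minimal model program for the moduli space of stable curves: independent boundary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the log canonical models of $(\M_g,\sum\alpha_i\delta_i)$ when the coefficients vary independently. Let $\alpha_0>17/28$ and let the other $\alpha_i\in(0,1]$ be arbitrary. We prove that the model is the good moduli space of an open stack of reduced local complete intersection curves if and only if the coefficients satisfy explicit four-point inequalities. The curves that occur have singularities among $A_1,\dots,A_5,D_4$, and the contractions between neighboring models come from open immersions of stacks. In particular, every model with all $\alpha_i>2/3$ is modular, and for $g\ge6$ the constant $2/3$ is optimal. We also determine exactly which models parametrize curves with only nodes, cusps and tacnodes.
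\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hassett--Keel program seeks moduli interpretations for the varieties that the minimal model program produces from $\M_g$. The boundary of $\M_g$ has many components, and nothing forces them to carry the same coefficient. For $g\ge4$ and a rational vector $\ba=(\alpha_0,\dots,\alpha_{\lfloor g/2\rfloor})$ with entries in $(0,1]$, put
\[
L_\ba=K_{\FM_g}+\sum_i\alpha_i\delta_i,\qquad
\M_g(\ba)=\Proj\bigoplus_{m\ge0}\Gamma(\FM_g,\lfloor mL_\ba\rfloor).
\]

Most earlier work concerns the diagonal $\alpha_i=\alpha$. Hassett and Hyeon showed that elliptic tails give way to cusps at $\alpha=9/11$ \cite{HH1}. They then constructed the flip at $7/10$, where elliptic bridges give way to tacnodes, by the GIT of bicanonical curves \cite{HH2}. Alper, Fedorchuk, Smyth and van der Wyck extended these results to pointed curves and constructed the flip at $2/3$ \cite{AFSV,AFS2,AFS3}. Further critical values $19/29$, $12/19$, $17/28,\dots$ are predicted in \cite{AFS1}. Recently, Tasin and Viviani restricted the singularities of $\Theta$-semistable curves \cite{TV}, and Gori, Modin and Pernice constructed proper, in general non-projective, moduli spaces of curves with singularities up to $A_5$ \cite{GMP}.

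Off the diagonal, Codogni, Tasin and Viviani constructed partial versions of the first flip \cite{CTV1}. They described the models in a region where these are regular contractions of $\M_g$, and asked whether the whole chamber decomposition of the adjoint divisors is modular \cite[Question 3]{CTV2}. Gori described the partial $\bQ$-factorializations of $\M_{g,n}(7/10)$ \cite{Gor}. Alper and Halpern-Leistner ask for the chambers with tacnodal interpretations, and for an extension of the decomposition through $19/29$ \cite[Problems 5.6 and 5.7]{AHL}.

Here we decide, for every $\ba$ with $\alpha_0>17/28$, whether $\M_g(\ba)$ is a moduli space of reduced local complete intersection (lci) curves. When it is, so are the models for nearby vectors $\bb,\bb'$, and the diagram
\[
\xymatrix{\M_g(\bb)\ar[dr]&&\M_g(\bb')\ar[dl]\\&\M_g(\ba)&}
\]
is induced by open immersions of stacks. The flip of \cite{HH2} is the case in which all three vectors are diagonal and $\alpha=7/10$.

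Two examples show what happens. First attach three curves to an elliptic curve. If the coefficients of the three nodes are close to $1$, the elliptic curve is replaced by an ordinary triple point soon after $\alpha_0$ passes $2/3$. On the diagonal this is predicted only at $5/9$. Next attach four curves to a rational curve. Suitable coefficients destabilize this configuration too, but no lci singularity is available to replace it. We prove that this is the only obstruction to modularity in our range.

The model at $7/10$ is an input to our proof. All other walls are crossed by an induction on the separating boundary divisors. The method stops at $17/28$, where genus two bridges with non-separating nodes have to be flipped, and we do not settle modularity below that value.

Section~\ref{S:results} states the results and outlines the argument. Section~\ref{S:gms} proves a general wall-crossing criterion. Section~\ref{S:unstable} collects the degenerations that detect unstable curves, and Section~\ref{S:pos} proves the positivity statement that starts the induction. The induction is carried out in Section~\ref{S:induction} and applied in Section~\ref{S:proofs}. We work over $\mathbb C$.

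\section{Statement of results and strategy of proof}\label{S:results}

\subsection{Semistable curves}
Let $\cU_{g,n}$ be the stack of reduced connected projective lci curves of arithmetic genus $g$, with $n$ distinct smooth marked points and ample log dualizing sheaf. It is smooth, and the complement of $\FM_{g,n}$ has codimension at least two (\S\ref{SS:stack}). Line bundles on $\FM_{g,n}$ and their sections therefore extend uniquely.

By a \emph{section} of a $\bQ$-line bundle $L$ we mean a section of a positive multiple of $L$. A point of a stack $\cU$ is \emph{semistable} if some section of $L$ is nonzero there. These points form an open substack $\cU(L)$. We call $L$ \emph{modular} if $\cU(L)$ is nonempty and has a projective good moduli space \cite{Alp} on which $L$ descends to an ample class. The section ring of $L$ is then finitely generated, and its $\Proj$ is this moduli space (Lemma~\ref{L:recognize}).

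\subsection{The modular log canonical models}
Put $b_i=2-\alpha_i$, so that $L_\ba=13\lambda-\sum b_i\delta_i$. Define
\[
\tb_1=\max(b_1,12b_0-13),\qquad \tb_2=\max(b_2,30b_0-39),\qquad \tb_i=b_i\quad(3\le i\le g/2).
\]
For $i\ge1$ set $b_{g-i}=b_i$ and $\tb_{g-i}=\tb_i$. Passing from $b$ to $\tb$ removes fixed components along $\Delta_1$ and $\Delta_2$.

\begin{thm}\label{T:main}
Let $g\ge4$, $\alpha_0\in(17/28,1]$, and $\alpha_i\in(0,1]$ for $i\ge1$. The following are equivalent.
\begin{enumerate}
\item For all positive integers with $i+j+k+l=g$,
\begin{equation}\label{E:four}
\tb_i+\tb_j+\tb_k+\tb_l>\tb_{i+j}+\tb_{i+k}+\tb_{i+l}.
\end{equation}
\item $L_\ba$ is modular, so that $\M_g(\ba)$ is the good moduli space of $\cU_g(L_\ba)$.
\item The log canonical ring is finitely generated, and on some open substack of $\cU_g$ the natural rational map to $\M_g(\ba)$ is a good moduli space.
\end{enumerate}
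When these hold, every singularity of a semistable curve is one of $A_1,\dots,A_5,D_4$. Moreover, for $\bb$ close to $\ba$ we have $\cU_g(L_\bb)\subset\cU_g(L_\ba)$, and this inclusion induces a birational morphism $\M_g(\bb)\to\M_g(\ba)$.
\end{thm}

\begin{coro}\label{C:cube}
If all $\alpha_i>2/3$, then $L_\ba$ is modular. For $g=4$ and for $g\ge6$, condition \textup{(3)} fails when $\alpha_2\le2/3$ and the other coefficients equal $1$.
\end{coro}

The next statement has no restriction on $\alpha_0$.

\begin{coro}\label{C:tac}
Let $g\ge4$ and let all $\alpha_i\in(0,1]$. Then $L_\ba$ is modular, with only nodes, cusps and tacnodes on its semistable curves, if and only if \eqref{E:four} holds, $b_2>40b_0-52$, and
\[
b_i+b_j+b_k>12b_0-13\qquad(i,j,k\ge2,\ i+j+k=g-1).
\]
In this region $\cU_g(L_\ba)$ is locally constant on each cell of the arrangement
\begin{gather*}
b_1=12b_0-13,\qquad 10b_0=13,\\
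b_i+b_j=12b_0-13\ \ (j-i\text{ odd}),\qquad b_i=b_j\ \ (j-i\text{ even}),
\end{gather*}
where $1\le i<j\le g-1$.
\end{coro}

\subsection{Pointed curves}
The induction needs a statement that survives cutting a curve at a separating node. A \emph{side} is a pair $(i,S)$ with $0\le i\le g$ and $S\subset[n]$, other than $(0,\emptyset)$ and $(g,[n])$. Sides with disjoint sets can be added. A \emph{type} is an unordered pair of complementary sides, neither of the form $(0,\{j\})$. Types $e$ index the separating boundary divisors $\Delta_e$, and $\delta_0$ is the class of the remaining boundary divisor. A type is \emph{essential} if both sides have positive genus. It is \emph{short} if one side is $(1,\emptyset)$ or $(2,\emptyset)$.

Fix a real number $u$ and put $u_+=\max(u,0)$. A \emph{weight system} is a real function $c$ on sides that agrees on complementary sides. Write $c_j=c(0,\{j\})$ and
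\[
L_c=(10-u)\lambda-\delta_0-\sum_ec(e)\delta_e+\sum_jc_j\psi_j.
\]
The class $L_\ba/b_0$ has this form with $u=10-13/b_0$, and $\alpha_0>17/28$ means $u<2/3$. We call $c$ \emph{light} if $c<2+u$ on $(1,\emptyset)$ and on all essential types.

\begin{defn}
A weight system is \emph{admissible} if $u<2/3$ and the following hold.
\begin{enumerate}
\item[(W1)] All values of $c$ exceed $2/3$.
\item[(W2)] On an essential type, $c<2+u_+$ if the type is short, and $c<2$ otherwise.
\item[(W3)] If $a+a'+z=(g,[n])$ and $z$ has positive genus, then $c(z)<c(a)+c(a')$. For $z=(2,\emptyset)$ we add $u_+$ to the right side. For $z=(1,\emptyset)$ the condition is waived if $c$ is light.
\item[(W4)] If $a_1+\dots+a_k=(g,[n])$ with $k\ge4$, then $\sum_jc(a_j)\psi_j-\sum_Jc(\sum_{j\in J}a_j)\delta_J$ is ample on $\M_{0,k}$. Here $\delta_J$ runs over the boundary divisors.
\end{enumerate}
An admissible system is \emph{strict} if it does not need the waiver in (W3).
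\end{defn}

Each side $(i,S)$ of a type determines a weight system in genus $i$ with marked points $S\cup\{*\}$, namely the one that agrees with $c$ on sides not containing $*$. These two systems are the \emph{pieces} of the type. A system is \emph{dead} if
\[
g=1,\ n\le3,\ \textstyle\sum c_j<2+u,\qquad\text{or}\qquad (g,n)=(2,1),\ c_1<3u.
\]
Otherwise it is \emph{live}. A type is live if both its pieces are, and dead otherwise. Modularity of real classes is defined in \S\ref{SS:recognize}.

\begin{thm}\label{T:pointed}
Let $2g-2+n>0$ and $(g,n)\ne(2,0)$. If $c$ is admissible and live, then $L_c$ is modular, and its semistable locus meets $\Delta_e$ for every live type $e$.
\end{thm}

\subsection{Roadmap}
The proof of Theorem~\ref{T:pointed} has three parts.
\begin{enumerate}
\item We show that modularity persists when a multiple of a divisor is added, provided that it persists on the divisor itself (Proposition~\ref{P:wall}). This requires no list of the strictly semistable curves.
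\item We find a modular class whose separating weights are very large. Its model is $\M_{g,n}$ or lies over $\M_{g,n}(7/10)$. The main point is that the class stays ample for all $u<2/3$ (Proposition~\ref{P:nef}).
\item We lower the separating weights to the required values. Each $\Delta_e$ is finitely covered by a product of smaller stacks, so induction supplies the hypothesis of (1). New singularities enter through the pieces of genus one and two. Condition (W4) takes care of the pieces of genus zero.
\end{enumerate}

\section{Semistable loci and good moduli spaces}\label{S:gms}

In this section $\cU=[U/\mathrm{GL}_r]$, where $U$ is smooth, connected and quasi-projective, and $\mathrm{Pic}(\cU)_\bQ$ has finite dimension. A \emph{model} of $L$ is a nonempty open substack with a projective good moduli space on which $L$ descends to an ample class.

\subsection{Recognizing the semistable locus}\label{SS:recognize}

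\begin{lemma}\label{L:recognize}
Let $\cX\to X$ be a model of $L$. Either of the following implies that $\cX=\cU(L)$ and that $L$ has the same sections on $\cU$ as on $X$.
\begin{enumerate}
\item[(a)] $\cU\setminus\cX$ is the common zero locus of some sections of $L$.
\item[(b)] Every section of $L$ on $\cX$ extends to $\cU$ and vanishes on each prime divisor disjoint from $\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Finitely many such sections, of the same degree, define a finite morphism from $X$ to a projective space. Every section on $\cX$ is thus integral over the ring they generate. It extends because $\cU$ is normal, and it vanishes wherever they all do.

(b) Let $s$ be a section. The preimage of $\cX_s$ in $U$ is affine, so its complement in $U_s$ has pure codimension one. A component of this complement would be a divisor disjoint from $\cX$ on which $s$ does not vanish. Hence $\cU_s=\cX_s$.
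\end{proof}

By (a), a positive combination of modular classes with the same semistable locus is again modular with that locus. We call a real class modular with locus $\cX$ if it is a convex combination of rational classes that are. Equivalently, all nearby rational classes in the smallest rational affine subspace containing it are modular with locus $\cX$.

For a good moduli space $\cX\to X$ and a class $M$, let $\cX^M\subset\cX$ be the locus that is $M$-semistable locally over $X$. It has a good moduli space, projective over $X$, on which $M$ is relatively ample. Its formation commutes with finite pullback. By variation of GIT \cite{DH,Tha} over an affine cover of $X$, it is constant on the open cones of a finite rational fan, and can only grow on their faces. In particular it is defined for real $M$.

\begin{lemma}\label{L:perturb}
Let $L$ be modular with locus $\cX$.
\begin{enumerate}
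\item[(a)] Let $\xi:\cV\to\cU$ be finite, with $\cV$ smooth and connected. If $\xi^{-1}\cX\ne\emptyset$, then $\xi^*L$ is modular with locus $\xi^{-1}\cX$.
\item[(b)] If $M$ is sufficiently small and $\cX^M\ne\emptyset$, then $L+M$ is modular with locus $\cX^M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For rational classes the stated loci are models, and Lemma~\ref{L:recognize}(a) applies. In (b) one uses sections on $\cX$ that cut out $\cX\setminus\cX^M$, multiplied by high powers of sections of $L$. The real case and the uniformity in $M$ follow by taking convex combinations, since the fan is finite.
\end{proof}

\subsection{Crossing a wall along a divisor}
We use the following results for quotient stacks of finite type with affine diagonal.
\begin{itemize}
\item A point $x$ with reductive stabilizer $G$ has a \emph{chart}: an affine \'etale map from some $[\Spec R/G]$ that takes a fixed point to $x$ and preserves its stabilizer \cite{AHR}.
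\item (Luna's lemma.) Suppose an affine \'etale map of stacks with good moduli spaces takes a closed point to a closed point and preserves its stabilizer. Then, on a saturated neighborhood, it is the base change of an \'etale map of moduli spaces \cite{AHR}.
\item A stack has a good moduli space if the closure of every $\mathbb C$-point has one, and every closed point has a chart that takes closed points to closed points and preserves their stabilizers \cite[Theorem 1.2]{AFS2}.
\item A stack with charts at all closed points has a proper good moduli space if it is the image, under a finite map, of a stack that has one \cite[Proposition 1.4]{AFS2}.
\end{itemize}
The next proposition is in the spirit of the local variation of GIT in \cite{AFSV,AFS2}, but its hypothesis is checked on a divisor.

\begin{prop}\label{P:wall}
Let $L^-$ be a rational modular class with locus $\cX\to X$. Let $\cD$ be a prime divisor meeting $\cX$, and let $L=L^-+t\cD$ with $t>0$ rational. Assume:
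\begin{enumerate}
\item[(a)] $\cD\cap\cX$ lies in an open substack $\cD_0\subset\cD$ with a projective good moduli space $D_0$ on which $L$ descends to an ample class;
\item[(b)] every section of $L$ on $\cX$ extends to $\cU$ and vanishes on each prime divisor disjoint from $\cX$.
\end{enumerate}
Then $L$ is modular. Its locus is the union of $\cX$ and the points that specialize into $\cD_0$.
\end{prop}

\begin{proof}
\emph{Step 1: the divisor.} Both $L$ and $L^-$ descend on $\cD\cap\cX$, and $\mathcal O(\cD)$ is trivial off $\cD$. So a multiple of $\mathcal O(\cD)$ descends to $X$, and $\cX\setminus\cD$ is saturated in $\cX$.

We claim that $\cD\cap\cX=\cD_0^{-\cD}$. Sections of $L^-$ give the inclusion $\subset$. For $0<\e<t$, the class $L-\e\cD$ is ample on the moduli space $D^-$ of $\cD\cap\cX$. It is generated there by products of sections of $L$ on $\cD_0$ and sections of $L^-$. These products vanish off $\cX$. By integrality, so does every section of $L-\e\cD$ on $\cD_0$. This proves the claim. Let $q:D^-\to D_0$ be the induced map.

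\emph{Step 2: charts.} For each closed point $x$ of $\cD_0$ choose a chart $f:\cW\to\cU$ at $x$. Let $Q$ be the moduli space of $\cW$ and $o\in Q$ the distinguished point. We shrink $Q$ around $o$ as needed. Put $\cW_\cD=f^{-1}\cD$, with image $Q_\cD\subset Q$. By Luna's lemma we may assume that $\cW_\cD=\cD_0\times_{D_0}Q_\cD$, with $Q_\cD\to D_0$ \'etale.

Put $\cW^-=\cW^{-\cD}$, with moduli space $Q^-$ projective over $Q$, and let $F$ be the fiber of $Q^-$ over $o$. Over $Q\setminus Q_\cD$ we have $\cW^-=\cW$. Furthermore,
\begin{equation}\label{E:null}
\text{every point of $\cW^-$ over $Q_\cD$ lies in $\cW_\cD$.}
\end{equation}
Indeed, a section of $-\cD$ times a power of the equation of $\cD$ is a function on $Q$ that vanishes on $Q_\cD$.

By Step 1 and \eqref{E:null}, the part of $\cW^-$ over $o$ maps into $\cX$. After shrinking, all of $\cW^-$ does. Pulling back sections of $L^-$ then shows that $\cW^-=f^{-1}\cX$. The description of $\cW_\cD$ shows that $F$ maps bijectively to the fiber of $q$ over the image of $x$. It also shows that the closed points of $\cW^-$ over $F$ map to closed points of $\cX$ with the same stabilizers. By Luna's lemma and the properness of $Q^-\to Q$, we may assume that $Q^-\to X$ is \'etale and $\cW^-=\cX\times_XQ^-$.

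Let $\cX_0$ be the union of $\cX$ and the images of the charts. It is open, it is the set described in the proposition, and $\cX_0\cap\cD=\cD_0$. A point specializing to $x$ lifts to a point of $\cW$ over $o$. So, by \eqref{E:null}, no point of $\cX\setminus\cD$ specializes into $\cD_0$. Hence $\cX\setminus\cD$ is stable under specialization of $\mathbb C$-points in $\cX_0$. The closed points of $\cX_0$ are therefore those of $\cD_0$ and those of $\cX\setminus\cD$. Our charts take closed points to closed points and preserve their stabilizers. Luna's lemma provides such charts on $\cX\setminus\cD$ as well.

\emph{Step 3: uniqueness of lifts.} We show that a point $y$ has at most one lift lying over a point $o$, counting all charts together. Take an arc $\gamma:\Spec\mathbb C[[s]]\to\cU$ through $y$ with generic point in $\cX$. A lift of $y$ over $o$ determines a lift of $\gamma$ to $\cW$. By properness, it also determines an arc in $Q^-$ with closed point in $F$. This arc lifts the arc in $X$ defined by the generic point of $\gamma$.

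The various $F$ inject into $X$ with disjoint images. So $\gamma$ determines the chart and the closed point of the arc in $Q^-$. It determines the whole arc, since $Q^-\to X$ is \'etale. As $\cW^-=\cX\times_XQ^-$, it determines the lift of the generic point. Since $f$ is separated, it determines the lift of $y$.

\emph{Step 4: existence.} If $y\in\cX\setminus\cD$, its closure in $\cX_0$ is closed in $\cX$ and so has a good moduli space. Otherwise $y$ specializes to a closed point $x\in\cD_0$. By Step 3, $x$ is the only closed point of $\overline{\{y\}}$. Now $f^{-1}\overline{\{y\}}$ is the closure of a finite set, so it has finite image in $Q$. Its part over $o$ is thus open and closed. This part is \'etale over $\overline{\{y\}}$ with exactly one point in each fiber, so it is isomorphic to $\overline{\{y\}}$. It is closed in $\cW$, so it has a good moduli space. By \cite[Theorem 1.2]{AFS2}, $\cX_0$ has a good moduli space $X_0$.

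\emph{Step 5: projectivity.} \'Etale locally, $X\to X_0$ is an isomorphism or one of the maps $Q^-\to Q$. It is therefore proper and surjective, and $X_0$ is proper. The class $L$ descends to $X_0$ and is ample on $D_0$. On $X$ it is nef on $D^-$, and it is the sum of an ample class and an effective class supported on $D^-$. So it is nef, and it is big on each subvariety not contained in $D^-$. By the Nakai--Moishezon criterion \cite[Theorem 3.11]{Kol}, it is ample on $X_0$. Lemma~\ref{L:recognize}(b) finishes the proof.
\end{proof}

The resulting locus depends only on $\cX$ and $\cD_0$. Hence the proposition also holds for real $L^-$ and rational $t$, provided that (b) holds for the nearby rational classes.

\section{Unstable curves}\label{S:unstable}

\subsection{The stack of lci curves}\label{SS:stack}
The stack $\cU_{g,n}$ is of finite type \cite[\S2.2]{TV}, and pluricanonical embeddings present it as a quotient stack. Deformations of a reduced lci curve are unobstructed and map smoothly onto those of its singular points. In the versal deformation of such a point, the critical locus is irreducible, and a general singular fiber has a single node \cite{Loo}. Thus $\cU_{g,n}$ is smooth and connected, and the non-nodal curves have codimension at least two. Smoothness and the codimension bound hold without the ampleness condition too.

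We need three standard adjacencies, obtained by adding terms of low order to the equations. A singularity other than a node deforms to a cusp. One that is not of type $A$ deforms to $D_4$. One that is not among $A_1,\dots,A_5,D_4$ deforms to $A_6$, to $D_5$, or to the elliptic fourfold point $S_5$.

The nodes near a cusp are non-separating. By irreducibility of the critical locus, a separating node can therefore specialize only to a node, which is then separating of the same type. So the gluing map
\[
\xi_e:\cU_{i,S\cup\{*\}}\times\cU_{g-i,S^c\cup\{*\}}\longrightarrow\cU_{g,n}
\]
is finite, with image $\Delta_e$. The usual formulas on $\FM_{g,n}$ show that $\xi_e^*L_c$ is the sum of the classes of the two pieces. Its semistable locus is the product of theirs.

\subsection{Degenerations to atoms}
On a $\Gm$-equivariant family over $\bA^1$, a section of $mL$ restricts to a multiple of $s^{mw}$, where $s$ is the coordinate and $w$ is the \emph{weight} of the family. If $w<0$, the general fiber is unstable. If $w=0$, the same sections vanish at the general and special fibers.

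The \emph{atom} of a quasi-homogeneous singularity is its affine model, completed by a smooth point on each branch. Suppose it lies in a curve. Put $\gamma_i=1$, $c(e)$, $c_j$ or $0$, according as the $i$th added point is a non-separating node, a node of type $e$, the $j$th marked point, or none of these. The characters computed in \cite{AFS1} give the following character $\chi$ of $L_c$.
\[
\begin{array}{c|c|c}
\text{singularity}&(\lambda,\ \text{local discriminant})&\chi\\ \hline
A_2,\ A_3,\ D_4,\ S_5&(1,12)&\sum\gamma_i-2-u\\
A_4&(4,40)&\gamma_1-4u\\
A_5&(3,30)&\gamma_1+\gamma_2-3u\\
D_5&(4,40)&\gamma_1+3\gamma_2-4u\\
A_6&(9,84)&\gamma_1+6-9u
\end{array}
\]
For $D_5$, the second branch is the smooth one. We use two kinds of degeneration.

First, suppose $C$ has one of these singularities. A weighted blow-up of $C\times\bA^1$ degenerates $C$ to its partial normalization with the atom attached. We then contract any unstable components. The weight is $-\chi$, so $C$ is unstable if $\chi>0$.

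Second, for $m\le3$ the curves in $\cU_{1,m}$ without separating nodes form a stack $\cE_m\simeq[\bA^{m+1}/\Gm]$ \cite{LP}. For $m=1,2$, the curves $y^2=x^{m+4}+a_2x^{m+2}+\dots+a_{m+4}$, marked at infinity, form a stack $\cH_m\simeq[\bA^{m+3}/\Gm]\subset\cU_{2,m}$. The actions have positive weights, and the origins are the atoms of $A_2,A_3,D_4$ and $A_4,A_5$. A curve containing a nodally attached member of one of these families degenerates to a curve containing the atom, with weight $\chi$. Forgetting the second point identifies $\cH_2$ with an open substack of $\cU_{2,1}$. An $A_5$ point with $\gamma_2=0$ is called \emph{dangling}.

An \emph{elliptic chain} is an unmarked chain of connected genus one curves, joined by tacnodes and attached at its ends by nodes. A chain of length one is an \emph{elliptic bridge}. An elliptic chain degenerates to a rosary, that is, a chain of rational curves joined by tacnodes, and the weights at the tacnodes alternate in sign \cite[\S10]{HH2}. If the end nodes are non-separating, the total weight is $-u$. Such curves are therefore unstable when $u>0$.

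\begin{lemma}\label{L:dead}
Let $c$ be any rational weight system. If $c$ is dead, $L_c$ has no nonzero sections. If $e$ is a dead type, all sections vanish on $\Delta_e$, and lowering $c(e)$ changes neither the sections nor the semistable locus. A section defined off the dead divisors extends over them.
\end{lemma}

\begin{proof}
For a dead system, sections restrict to polynomials of negative degree on the open substack $\cE_n$ or $\cH_2$. Pulling back by $\xi_e$ gives the vanishing on $\Delta_e$. Now suppose a section has a pole along a dead divisor. Clearing its poles exactly gives a section, for a system with smaller weights, that does not vanish on this divisor. The divisor is still dead, so this is impossible. The assertion about lowering $c(e)$ follows.
\end{proof}

Let $\tilde c$ be obtained from $c$ by raising each dead type to its least live value. By the lemma, $L_c$ and $L_{\tilde c}$ have the same section ring, and $\cU(L_c)\subset\cU(L_{\tilde c})$. So we may test instability with $\tilde c$. For example, if $\tilde c>0$, an unmarked elliptic tail attached at a tacnode is unstable, because $\tilde c(1,\emptyset)\ge2+u$.

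\begin{lemma}\label{L:sing}
Let $n=0$, $g\ge4$, $u<2/3$ and $c>2/3$. Then semistable curves have only singularities $A_1,\dots,A_5,D_4$.
\end{lemma}

\begin{proof}
Semistability is open, so it suffices to show that $\chi>0$ for $A_6$, $S_5$ and $D_5$, using $\tilde c$. This is clear for $A_6$. In the other two cases it is clear if all $\gamma_i>2/3$. Ampleness of the dualizing sheaf allows $\gamma_i=0$ only on the cuspidal branch of $D_5$. Then $\gamma_2=\tilde c(2,\emptyset)$ is positive and at least $3u$, so $3\gamma_2>4u$.
\end{proof}

\section{Positivity over the first flip}\label{S:pos}

Let $g\ge2$ and $(g,n)\ne(2,0)$. Let $\cZ\subset\cU_{g,n}$ be the stack of curves with only nodes, cusps and tacnodes, and with no unmarked elliptic tail attached at a node or tacnode. It is a model of $\Lambda=10\lambda-\delta+\psi$, by \cite{HH2} and its pointed extension \cite{AFS2,AFS3}. The only divisor it misses is $\Delta_{1,\emptyset}$, which is dead. So $\cZ=\cU(\Lambda)$. The curves in $\cZ$ without tacnodes are the \emph{pseudostable} curves. Their moduli space $\M^{ps}_{g,n}$ is obtained from $\M_{g,n}$ by contracting elliptic tails \cite{HH1,CTV1}.

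Write $\delta^{es}$ and $\delta^{sh}$ for the sums over essential and short types. Put
\[
N=10\lambda-\delta_0-2\delta^{es},\qquad \omega_j=\psi_j-\sum_{S\ni j}\delta_{0,S}.
\]
These classes are nef on $\M_{g,n}$. The first is pulled back from $\M_g$, where it is nef by \cite[\S6]{GKM}. The second is the pullback of $\psi$ from $\M_{g,1}$. Both are trivial on families of elliptic tails, so they descend to $\M^{ps}_{g,n}$. In genus two, $N=0$.

Let $0\le u<2/3$ and $c_j>u$. If $g=2$, assume that $c_1\ge4u$ when $n=1$, and that $\sum c_j\ge3u$ when $n\ge2$. Define
\[
P=N+\sum c_j\omega_j-u(\lambda+\delta^{sh}).
\]
Thus $P=L_p$, where $p$ is $2$ on essential types and $\sum_{j\in S}c_j$ on $(0,S)$, increased by $u$ on short types.

\begin{prop}\label{P:nef}
The stack $\cZ^P$ contains every pseudostable curve without a non-separating elliptic bridge, and $P$ is nef on its good moduli space.
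\end{prop}

Since $\Lambda$ is big, $\cZ^P=\cU(\Lambda+\e P)$ is nonempty. The class $\Lambda$ has weight zero on tacnodes and rosaries. A separating tacnode has $\chi>0$ for $P$, because one $\gamma_i$ is at least $2$ and the other exceeds $u$. Hence curves in $\cZ^P$ have no separating tacnodes. If $u>0$, they have no non-separating elliptic chains either.

Take a general smoothing of a pseudostable curve $C$ and replace its limit by a curve in $\cZ^P$. If the new limit has a tacnode, then $C$ has a non-separating elliptic bridge. Otherwise the new limit is $C$. This proves the first assertion.

A complete curve in the moduli space lifts to the stack after a finite cover. So it remains to prove that $\deg P\ge0$ on every family in $\cZ^P$ over a complete smooth curve $T$. As in \cite{CH,AFS3}, we cut the family into components and combine slope inequalities with the Hodge index theorem. From now on we write classes for their degrees.

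\subsection{Inequalities for irreducible curves}

\begin{lemma}\label{L:ps}
Let $M=N$ or $\omega_j$, and let $\e>0$. Every curve in $\cZ$ without separating tacnodes is semistable for $M+\e(\Lambda-\delta_{1,\emptyset})$.
\end{lemma}

\begin{proof}
The class $M$ is a limit of ample classes on $\M^{ps}_{g,n}$, whose sections extend to $\cZ$. So $\cZ^M$ contains all pseudostable curves, and $\M^{ps}_{g,n}$ surjects onto its moduli space. There $M$ is nef and $M+a\Lambda$ is ample for $a\gg0$. Hence $M+\e\Lambda$ is ample. Its pullback to $\M_{g,n}$ is the class in the statement, so pseudostable curves are semistable. A curve with non-separating tacnodes and the corresponding curve with elliptic bridges have a common degeneration. Both degenerations have weight zero.
\end{proof}

Thus $N\ge0$ and $\omega_j\ge0$ on our family. This proves Proposition~\ref{P:nef} for $u=0$, and we now assume $u>0$.

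\begin{lemma}\label{L:slope}
Consider a family over $T$ of reduced connected lci curves of genus $h\ge2$ without rational tails. Suppose the general fiber is integral, with only nodes, cusps and tacnodes. Let $\sigma_1,\sigma_2$ be sections in the smooth locus. Then $\omega\cdot\sigma_1\ge0$, and:
\begin{enumerate}
\item[(a)] if $h\ge3$, then $N\ge u(\lambda+\delta_2)$, where $\delta_2$ counts nodes with a side of genus two;
\item[(b)] if $h=2$, then $3\,\omega\cdot(\sigma_1+\sigma_2)\ge2\lambda+2\sigma_1\cdot\sigma_2$ and $4\,\omega\cdot\sigma_1\ge\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sections on $\FM_h$ or $\FM_{h,1}$ pull back by stabilization to all nodal curves, and then extend to all reduced lci curves. So a class has nonnegative degree if the general fiber is semistable for it. Lemma~\ref{L:ps} gives $\omega\cdot\sigma_1\ge0$ and $N\ge0$.

(a) Let $C$ be the general fiber. A subspace $V\subset H^0(\omega_C)$ generates a torsion-free sheaf. As $C$ has only double points, this sheaf is the direct image of a line bundle contained in $\omega_{C'}$, for some partial normalization $C'$. By Clifford's theorem its degree is at least $2(\dim V-1)$. So the canonical image is linearly semistable, and its cycle is Chow semistable \cite[Theorem 4.12]{Mum}.

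The Chow form is the resultant of two sections of $\omega$. It has degree $4h-4$ on the Hodge bundle and takes values in $\kappa=12\lambda-\delta$. It vanishes on the separating boundary, because separating nodes are base points of $\omega$. Dividing by the equation of that boundary and applying $\mathrm{SL}_h$-invariants, we find that $C$ is semistable for
\[
\kappa-\delta^{es}-\tfrac{4h-4}{h}\lambda=N-v\lambda,\qquad v=2-4/h\ge2/3.
\]
Apply Lemma~\ref{L:dead} with parameter $v$. For $h=3$ we may raise the weight of $\delta_2=\delta_1$ to $2+v$. For $h\ge4$ we may raise the weight of $\delta_2$ to $3v\ge2+v$. So $N\ge v(\lambda+\delta_2)$. Together with $N\ge0$, this gives (a).

(b) The Hodge index theorem gives $(\omega-\sigma_1-\sigma_2)^2\le0$, and $\omega^2=2\lambda+\delta^{es}\ge2\lambda$. Use $\sigma_i^2=-\omega\cdot\sigma_i$. The second inequality is the case $\sigma_1=\sigma_2$.
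\end{proof}

Return to the family in $\cZ^P$, and contract all rational tails. The marked points may now meet, and $\omega_j=\omega\cdot\sigma_j$. We merge marked sections that coincide identically and add their weights.

\subsection{Genus two}

\begin{lemma}\label{L:two}
Let $C$ have genus two, singularities of type $A$, and no rational tails. Let $\Sigma\ne\emptyset$ be a set of smooth marked points with $\omega(\Sigma)$ ample. Suppose that $C$ has no unmarked elliptic tail, nodal or tacnodal, and no non-separating elliptic bridge. Suppose also that $H^0(\omega(-x-y))\ne0$ for all distinct $x,y\in\Sigma$, or for $x=y$ if $|\Sigma|=1$. Then $C$ has no separating node, $|\omega|$ is a finite double cover of $\bP^1$, and $\Sigma$ is the support of a fiber.
\end{lemma}

\begin{proof}
If there is a separating node, $C$ is a chain whose two ends have genus one. Each end is marked. No nonzero section of $\omega$ vanishes at a smooth point of each end, which is a contradiction. So $\omega$ is globally generated \cite{Cat}. A maximal connected subcurve contracted by $|\omega|$ is marked and is a whole fiber. It therefore contains $\Sigma$. Its complement is an unmarked elliptic bridge or tacnodal elliptic tail, and these are excluded.
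\end{proof}

Let $g=2$. Suppose first that there are two distinct sections $\sigma_1,\sigma_2$. Then $\delta_{0,[n]}\le\sigma_1\cdot\sigma_2$, so
\[
P\ge\sum c_j\omega_j-u(\lambda+\sigma_1\cdot\sigma_2).
\]
If there is only one section, put $\sigma_2=\sigma_1$. Then $P\ge u(4\omega_1-\lambda)$. For $n\ge2$ this uses $\delta_{0,[n]}\le-\omega_1$.

Consider the evaluation map from the Hodge bundle to the direct image of $\omega|_{\sigma_1+\sigma_2}$. If its determinant is nonzero for some choice of the pair, then $\omega_1+\omega_2\ge\lambda+\sigma_1\cdot\sigma_2$, and $P\ge0$ follows.

Otherwise Lemma~\ref{L:two} applies to the general fiber, so there are at most two sections. It then applies to every fiber. Hence $\omega(-\sigma_1-\sigma_2)$ is trivial on the fibers and $\delta^{es}=0$. It follows that $\omega_1=\omega_2$ and $3\omega_1=\lambda+\sigma_1\cdot\sigma_2$. With two sections we get $P\ge(\sum c_j-3u)\omega_1\ge0$. With one we get $4\omega_1=\lambda$, and again $P\ge0$.

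\subsection{Cutting the family}
Now let $g\ge3$, and let $C$ be the general fiber. After base change, each component $Y$ of $C$ sweeps out a family $\cC_Y$, and the points where $Y$ meets other components are sections. We call these sections the \emph{legs} of $Y$.

Where $\cC_Y$ meets $\cC_{Y'}$, both are smooth over $T$. The local equation is $y(y-q(x))=0$, with $q$ monic of degree one or two. So the legs are disjoint, except that two nodes joining $Y$ to $Y'$ may \emph{collide} in a tacnode. If they meet to order $r$, a blow-up replaces the tacnode by two rational curves joined by the two nodes. Each is attached by a node of thickness $r$, which we call a \emph{collision node}. This lowers $\lambda$ by $r$ and $\delta_0$ by $10r$, so it raises $P$ by $ur$. We make these modifications, and charge the amount $ur$ to the two collision nodes.

Normalizing along a tacnodal section raises $\lambda$ by $\psi$ and $\delta_0$ by $12\psi$, where $\psi$ is the common cotangent class of its two legs. The original degree of $P$ is therefore $\sum_YP_Y$, where
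\begin{equation}\label{E:PY}
P_Y=(10-u)\lambda-\delta_0+\sum_jc_j\psi_j-\sum_\nu\gamma_\nu t_\nu
\end{equation}
is computed on $\cC_Y$. Here $j$ runs over the legs and marked points, and $\psi_j=-\sigma_j^2$. A leg has weight $1$ at a non-separating node and $p(e)$ at a node of type $e$. The two legs at a tacnode may have any weights with sum $2+u$. The index $\nu$ runs over the separating nodes in the fibers of $\cC_Y$, and $t_\nu$ is the thickness.

Group the legs of $Y$ into \emph{blocks}, one for each connected component $Z$ of $\overline{C\setminus Y}$. If $\nu$ splits a block, then $\gamma_\nu=1$, plus its share of $u$ if $\nu$ is a collision node. Otherwise $\nu$ separates the whole fiber, and $\gamma_\nu$ is $2+u$ or $2$ according as its type is short or not.

A \emph{link} is an unmarked subcurve meeting the rest of $C$ in exactly two points, neither of them separating, which is one of the following: a smooth rational curve, an irreducible curve of genus one, or two smooth rational curves joined by two nodes.

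\begin{lemma}\label{L:links}
The tacnodal weights can be chosen in $[1,1+u]$ so that the two weights of a rational link are equal, and those of a link of genus one have sum at least $2+u$.
\end{lemma}

\begin{proof}
Distinct links have no common component. They form maximal chains or cycles joined by tacnodes. Use the weight $1+u/2$ everywhere, except on chains with a nodal end. On such a chain start at the node, with weight $1$, and impose equality in each condition in turn. The weight on entering a link is then $1$ or $1+u$, and it changes exactly after a rational link.

If the other end is also a node, the last weight must be $1$. This holds when the number of rational links is odd. Suppose the number is even. If some link of genus one is entered with weight $1+u$, leave it with weight $1+u$ as well. This corrects the parity. If there is no such link, the rational links come in consecutive pairs. The chain is then a non-separating elliptic chain, which is excluded.
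\end{proof}

Call a block \emph{short} if $Z$ is unmarked and $p_a(Z)+\mathrm{length}(Y\cap Z)-1\le2$. There are no elliptic tails, separating tacnodes or non-separating elliptic bridges. So equality holds, and $Z$ is a genus two tail or a smooth rational curve. The weights of a short block are
\[
(2+u),\qquad(1,\,1+u),\qquad\text{or}\qquad(1,1,1).
\]
Every block has total weight at least $2$. If $\nu$ has short type, then one of its sides in the fiber of $\cC_Y$ is unmarked. That side either has genus two and no legs, or has genus zero and carries exactly one short block.

Call $Y$ \emph{small} if it is smooth and rational with three legs, all in one block. If exactly one of two colliding components is small, the other pays the whole charge. If neither is small, each pays half. We treat two small components together at the end. In all other cases we show that $P_Y\ge0$. Let $h$ be the arithmetic genus of $Y$.

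\subsection{Components of positive genus}
Let $h\ge1$. Contract the rational tails of $\cC_Y$, and let $\bar\sigma_j$ be the images of the sections. If $\nu$ has a rational side, let $S_\nu$ be the set of legs and marked points on it. This set contains a leg. We have
\[
\psi_j=\omega\cdot\bar\sigma_j+\sum_{\nu:\,j\in S_\nu}t_\nu.
\]
The weights listed above give $\sum_{j\in S_\nu}c_j\ge\gamma_\nu$, even if $Y$ pays in full for its collisions. The only exception occurs when $h=2$, there are at least two legs, and $S_\nu$ contains them all. The deficit is then at most $u$.

For $h\ge3$, Lemma~\ref{L:slope} now gives $P_Y\ge0$.

For $h=2$ with at least two legs, use $c_j\ge1\ge3u/2$ on two of them. Lemma~\ref{L:slope}(b) yields $u\lambda+u\,\bar\sigma_1\cdot\bar\sigma_2$, which also covers the deficit. With one leg and no marked point, the leg has weight $2+u\ge4u$, which suffices. With one leg $1$ and a marked point $2$, we have $c_1\ge2\ge7u/3$ and $c_2\ge u$, and we use
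\[
u\,\omega\cdot(\bar\sigma_1+\bar\sigma_2)+\tfrac{4u}3\,\omega\cdot\bar\sigma_1\ge u\lambda.
\]

For $h=1$ we have $\omega\cdot\bar\sigma_j=\lambda$ and $\delta_0=12\lambda$. So $P_Y\ge(\sum c_j-2-u)\lambda$. The coefficient is nonnegative, by Lemma~\ref{L:links} for a link and directly otherwise. This settles the case $\lambda\ge0$.

If $h=1$ and $\lambda<0$, add a \emph{virtual leg} $0$ as a new block that is not short. Give it weight $2+u$, put $\psi_0=-\lambda$, and place it on the genus one side of every $\nu$. Then, just as for $h=0$,
\begin{equation}\label{E:tree}
P_Y=\sum c_j\psi_j-\sum\gamma_\nu t_\nu.
\end{equation}

\subsection{The remaining components}
We prove that \eqref{E:tree} is nonnegative by placing weights on a graph, a device also used in \cite{Fed}. We need two facts.
\begin{enumerate}
\item[(I)] $\psi_i+\psi_j$ is at least the total thickness of the nodes separating $i$ from $j$.
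\item[(II)] If there are at least three legs and marked points, then $\psi_j\ge0$. If $j$ lies in a block $B$ and at least two legs lie outside $B$, then $\psi_j$ is at least the total thickness of the nodes separating $j$ from all legs outside $B$.
\end{enumerate}
For $h=0$ these follow from the standard formulas, and (I) is an equality. For $h=1$ they follow from the formula for $\psi_j$ and from $\lambda+\bar\sigma_i\cdot\bar\sigma_j\ge0$, which is the Hodge index theorem.

Give each pair a weight $a_{ij}\ge0$ with $\sum_ia_{ij}\le c_j$. By (I), it suffices that the total weight of the pairs separated by $\nu$ be at least $\gamma_\nu$. We call this total the \emph{cut} of $\nu$. Unspent weight may be added to the cut by (II).

\smallskip\noindent\emph{At least two blocks.} Arrange the blocks in a cycle, which has two edges if there are two blocks. For each edge between blocks of sizes $k$ and $k'$, add $1/kk'$ to every pair joining them. Inside a block of size $k\ge2$, give each pair the weight $(k-2)/k(k-1)$. In a short block of size three use $(1-u)/6$ instead. We have spent $2$ on each singleton block and at most $1$ on every other leg. A short block $B$ retains weights $r_j$ with sum $u$, and $r_j=u/3$ if $|B|=3$.

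If two legs lie outside $B$, use the $r_j$ through (II). Suppose only one leg $l$ lies outside $B$. If $c_l=2+u$, put $r_j$ on the pair $(j,l)$. This also serves the block $\{l\}$. If $c_l=2$, then $Y$ has a marked point $m$, since otherwise $l$ would bound an unmarked genus two tail. Put $r_j$ on the pair $(j,m)$. In each case we add $u$ to the cut of a node with $B$ alone on one side. If $|B|=3$, we add at least $u/3$ when the legs on one side form a proper subset of $B$.

We check the cuts. Suppose a side contains fractions $x$ and $y$ of two adjacent blocks. The edge between them contributes $x(1-y)+y(1-x)$. This function is at least $\min(x,1-x)$, and it satisfies the triangle inequality.
\begin{itemize}
\item If $\nu$ splits no block, its cut is at least $2$, and at least $2+u$ if its type is short.
\item Suppose $\nu$ splits a block of size $k$ that is not a short block of size three. Its cut is at least $2/k+(1-2/k)=1$.
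\item Suppose $\nu$ splits a short block $B$ of size three. If the legs on one side lie in $B$, its cut is at least $2/3+(1-u)/3+u/3=1$. Otherwise the side with one leg of $B$ contains a fraction $x>0$ of another block. The cycle contributes at least $\frac23(1+x)$, and $B$ contributes $(1-u)/3>1/9$. This is enough if $x\ge1/3$. If $x<1/3$, the other block is split and has at least four legs, so the previous case applies.
\item A collision node cuts off two legs of a block. Its cut is at least $2-2(k-2)/k(k-1)$, or $4/3+(1-u)/3+u/3$ for a short block of size three. Both are at least $5/3>1+u$.
\end{itemize}
So $P_Y\ge0$ even if $Y$ pays all its collision charges.

\smallskip\noindent\emph{One block.} Now $h=0$. Let $k$ be the number of legs.

If $k=2$ there are no collisions, since there are no separating tacnodes. Then $P_Y$ is $(c_1-1)\psi_1+(c_2-1)\psi_2$ plus the terms of the marked points. If $Y$ is marked, use (II). If not, $c_1=c_2$ and we use (I).

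If $k\ge4$, give every pair the weight $1/(k-1)$. All cuts are at least $1$. Those of collision nodes are at least $4/3>1+u/2$. This suffices unless $Y$ collides with a small component. Such a component meets $Y$ in exactly two legs. Apply the construction for two blocks to these two legs and the remaining ones. Every colliding pair lies in one of the two parts, so $Y$ can pay in full.

If $k=3$, then before collision charges $P_Y$ is the sum of $(c_j-1)\psi_j$ over the legs and $c_j\psi_j$ over the marked points. This is nonnegative. It remains to consider a collision between two small components $Y,Y'$. They are not joined by three nodes, as $g\ge3$, so only one pair of legs collides. On each component, the class $\psi$ of the third leg or of any marked point is at least the total thickness of the collision nodes. A marked point can therefore pay the charge. If there is none, then $Y\cup Y'$ is a link, or the third legs meet in a tacnode. In both cases their weights have sum at least $2+u$, and they pay the charge.

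This completes the proof of Proposition~\ref{P:nef}.\qed

\section{Modularity for pointed curves}\label{S:induction}

We prove Theorem~\ref{T:pointed} by induction on $3g-3+n$. Call a weight system \emph{full} if its class is modular and its semistable locus meets every prime divisor except the dead $\Delta_e$. By Lemmas~\ref{L:recognize}(b) and~\ref{L:dead}, it is enough to exhibit a model that misses only dead divisors.

\subsection{Lowering the weights}

\begin{lemma}\label{L:inherit}
The pieces of a live type of an admissible system are admissible.
\end{lemma}

\begin{proof}
Replacing $*$ by the complementary side $y$ maps sides of the piece to sides of the original system. This map respects addition. So (W1), (W4) and lightness are inherited. Conditions (W2) and (W3) could fail only if a side of positive genus containing $*$ were sent to $(2,\emptyset)$, with $u>0$. Then $y=(1,\emptyset)$ and $g\ge2$, so the type is dead by (W2).
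\end{proof}

\begin{lemma}\label{L:lower}
Let $c^0\ge c$ be admissible systems with the same $u$ and the same weights on the marked points. Suppose both are light or both are strict. If $c^0$ is full, so is $c$.
\end{lemma}

\begin{proof}
The light admissible systems form an open convex set, as do the strict ones. We can therefore pass from $c^0$ to $c$ through admissible systems, lowering one weight at a time. So consider a segment $L_t=L_0+t\delta_e$ of admissible classes with $L_0$ full. Only the type $e$ can change from live to dead along it. Once $e$ is dead nothing changes, by Lemma~\ref{L:dead}.

Suppose $L_t$ is full, with locus $\cX$. By Lemma~\ref{L:perturb}(b), $L_{t+\e}$ is modular with locus $\cX^{\delta_e}\supset\cX\setminus\Delta_e$. If $e$ is still live, then $\xi_e^{-1}\cX^{\delta_e}$ is the semistable locus of $\xi_e^*L_{t+\e}$. This is nonempty by induction. So $L_{t+\e}$ is full.

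Suppose next that $L_t$ is full and $e$ is live for all $t<\tau$. Then $e$ is live at $\tau$. By induction $\xi_e^*L_\tau$ is modular, with locus $\cV_0$, say.

We claim that $\cV_0$ is a union of fibers of $\xi_e$. Let two nodes of type $e$ cut a curve into a chain $C_1\cup C_2\cup C_3$, with $C_1$ and $C_2\cup C_3$ semistable. By Lemma~\ref{L:perturb}(a), $C_2$ and $C_3$ are semistable. So the node of $C_1\cup C_2$ has live type. By induction its divisor meets the semistable locus, and Lemma~\ref{L:perturb}(a) shows that $C_1\cup C_2$ is semistable. This proves the claim.

Thus $\cD_0=\xi_e(\cV_0)$ is open in $\Delta_e$, and $\cV_0\to\cD_0$ is finite. Stabilizers in $\cV_0$ have finite index in those of $\cD_0$, so the closed points of $\cD_0$ have reductive stabilizers. By \cite[Proposition 1.4]{AFS2}, $\cD_0$ has a proper good moduli space. The class $L_\tau$ descends to it and is ample, since this holds on a finite cover.

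For $t<\tau$ close to $\tau$, Lemma~\ref{L:perturb} gives $\Delta_e\cap\cU(L_t)\subset\cD_0$. Choose $\tau-t$ rational and apply Proposition~\ref{P:wall}. Its hypothesis (b) is Lemma~\ref{L:dead}. We find that $L_\tau$ is modular and that its locus contains $\cU(L_t)$. So $L_\tau$ is full, and hence the whole segment is.
\end{proof}

Let $c$ be admissible and live. In genus zero, $\cU_{0,n}=\M_{0,n}$ and (W4) gives the theorem. In the other cases we look for a full system above $c$. Below, $\eta>0$ is sufficiently small, and $\kappa=12\lambda-\delta+\psi$ is the ample class of \cite{Cor}.

\subsection{Genus one}
Write $c(S)=c(0,S)$ and $c(\emptyset)=0$. Then
\[
L_c=\Big(\sum c_j-2-u\Big)\lambda+\sum_{|S|\ge2}\Big(\sum_{j\in S}c_j-c(S)\Big)\delta_{0,S}.
\]
The coefficients of the $\delta_{0,S}$ are positive, by (W3) and because $c$ is live. If $\sum c_j=2+u$, then $n\le3$ by (W1), all types are dead, and $\cE_n$ is a model.

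Suppose $\sum c_j>2+u$. Put $c^0(S)=\sum_{j\in S}c_j-\eta(|S|-1)$. Its class $(\sum c_j-2-u-n\eta)\lambda+\eta\kappa$ is ample on $\M_{1,n}$. So $c^0$ is strict and full, and $c^0\ge c$. If $c$ is strict, Lemma~\ref{L:lower} applies.

Otherwise $c$ is light, and $c(I)+c(J)\le c([n])<2+u$ for some partition $[n]=I\sqcup J$. Put
\[
c^1(S)=(1-\theta)\big(c(S\cap I)+c(S\cap J)\big)+\theta\sum_{j\in S}c_j-\eta(|S|-1).
\]
Choose $\theta\in(0,1)$, and then $\eta$, so that $c([n])<c^1([n])<2+u$. Then $c^1\ge c$, and $c^1$ is light and strictly subadditive.

It suffices to check (W4) on $\M_{0,n+1}$, since the other cases are restrictions to boundary strata. There the first term of $c^1$ gives pullbacks of nef classes under forgetful maps. Additive functions give zero, and the last term gives $\eta\kappa$. So $c^1$ is strict, and hence full. Lemma~\ref{L:lower} now leads from $c^1$ to $c$.

\subsection{Higher genus}\label{SS:general}
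Let $g\ge2$. For now exclude the two cases
\begin{equation}\label{E:except}
(g,n)=(2,1),\ c_1\le4u,\qquad\text{and}\qquad(g,n)=(2,2),\ c_1+c_2\le3u.
\end{equation}
Let $c^0$ be $2-\eta$ on essential types and $\sum_{j\in S}c_j-\eta(|S|-1)$ on $(0,S)$, increased by $u_+$ on short types. It satisfies (W1)--(W3). Conditions (W2) and (W3) for $c$ give $c^0\ge c$.

Suppose $u\ge0$. Then $L_{c^0}=(1-\eta)P+\eta\Lambda$, where $P$ is formed with the parameters $u/(1-\eta)$ and $(c_j-\eta)/(1-\eta)$. On the moduli space of $\cZ^P$, the class $P$ is nef by Proposition~\ref{P:nef}, and $\Lambda+\e P$ is ample. So $\cZ^P$ is a model of $L_{c^0}$. The only divisor it misses is $\Delta_{1,\emptyset}$, which is dead. Thus $c^0$ is full.

To check (W4), map $\M_{0,k}$ to $\cZ^P$ by attaching fixed smooth curves, with cusps in place of unmarked elliptic tails. The class in (W4) is $\eta\kappa$ plus the pullback of $(1-\eta)P$, so it is ample. Both $c^0$ and $c$ are light, and Lemma~\ref{L:lower} applies.

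Suppose $u<0$. Then
\[
L_{c^0}=(1-\eta)N+\sum(c_j-\eta)\omega_j+\eta\kappa+(-u-2\eta)\lambda
\]
is ample on $\M_{g,n}$. So $c^0$ is strict and full, which settles the case of strict $c$. If $c$ is light, let $c^1$ be $2+u-\eta$ on essential types and equal to $c^0$ elsewhere. Its classes in (W4) are restrictions of positive combinations of $N$, the $\omega_j$ and $\kappa$. So $c^1$ is both strict and light, and $c^0\ge c^1\ge c$. Apply Lemma~\ref{L:lower} twice.

\subsection{The two remaining cases}
In the cases \eqref{E:except} we have $u>0$. Let $H\subset\cU_{2,n}$ be the closure of $\cH_n$. It is a prime divisor containing $\cH_n$ as an open substack. Its class is \cite{Log}
\[
3\psi_1-\lambda-\delta_{1,\emptyset}\quad(n=1),\qquad
\psi_1+\psi_2-\lambda-3\delta_{0,\{1,2\}}-\delta_{1,\emptyset}\quad(n=2).
\]
If $n=1$ and $c_1=3u$, then $L_c=uH+(2+u-c(1,\emptyset))\delta_{1,\emptyset}$, with both coefficients positive. Lemma~\ref{L:recognize}(b) applies to the open substack $\cH_2\subset\cU_{2,1}$, whose moduli space is a point.

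In the other cases put $L^v=L_c-(u-v)H$. This is the class of a system $c^v$ with parameter $v$, and the same types are dead for every $v$. Its character on the atom in $\cH_n$ is $v_0-v$, where $v_0=c_1-3u$ for $n=1$ and $v_0=c_1+c_2-2u$ for $n=2$. Note that $0<v_0\le u$.

Let $0<v<v_0$. Then $c^v$ is light, satisfies (W2), (W3) and $c^v_j>v$, and is not one of the cases \eqref{E:except}. It may violate (W1) or (W4). However, the only pieces of live types are of kinds $(0,3)$, $(1,1)$, $(1,2)$ and $(2,1)$, and we treat $n=1$ first. For these kinds and for $(2,2)$, the arguments above do not use (W4), and they use (W1) only through $c_j>u$ in genus two. So $c^v$ is full.

We claim that $H\cap\cU(L^v)\subset\cH_n$ when $v$ is close to $v_0$. After raising the dead types, the rational sides have weights greater than $v$, and $(1,\emptyset)$ has weight $2+v$. The atom of a $D_4$ point in genus two has either two non-separating nodes and a rational side, or a side $(1,\emptyset)$. So $\chi>0$, and semistable curves have singularities of type $A$. They have no elliptic tails or non-separating elliptic bridges.

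Take a semistable curve in $H$ and contract its rational tail, if it has one. By semicontinuity, Lemma~\ref{L:two} applies. So the curve lies in $\cH_n$, or $n=2$ and it is a member of $\cH_1$ with a rational tail attached. The latter degenerates with weight $c^v(2,\emptyset)-4v$. By (W3) this is negative at $v_0$, and hence near $v_0$. This proves the claim.

Proposition~\ref{P:wall}, with $\cD=H$ and $\cD_0=\cH_n$, shows that $L^{v_0}$ is full. By Lemma~\ref{L:perturb}(b), $L^{v_0+\e}$ is modular, and its locus contains $\cU(L^{v_0})\setminus H$. For $v>v_0$ all sections of $L^v$ vanish on $H$. As in Lemma~\ref{L:dead}, the sections and the semistable locus are then independent of $v>v_0$. Taking $v=u$ completes the proof of Theorem~\ref{T:pointed}.\qed

\section{Proof of the main theorem and applications}\label{S:proofs}

\subsection{The inequalities are sufficient}
Assume \eqref{E:four}. Put $b'_i=b_i$, except that
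\[
b'_1=\max(b_1,12b_0-13-\e),\qquad b'_2=\max(b_2,30b_0-39-\e).
\]
Choose $\e>0$ so small that $b'$ also satisfies \eqref{E:four}. Let $u=10-13/b_0$ and $c(i,\emptyset)=b'_i/b_0$. Since $(2+u)b_0=12b_0-13$ and $3ub_0=30b_0-39$, we have changed only dead types. By Lemma~\ref{L:dead} and Theorem~\ref{T:pointed}, it suffices to show that $c$ is admissible.

Conditions (W1) and (W2) follow from $1\le b_i<2$ and $1\le b_0<39/28$. Condition (W3) is clear unless $b'_z\ge2$, which requires $z$ to have genus $1$, $2$ or $g-2$. In the first case $c$ is light. In the second, $c(z)<3u<4/3+u$. In the third, the other two sides have genus one, and $3u<2(2+u)$.

For (W4), the case $k=4$ is \eqref{E:four}. Let $k\ge5$, and let $M$ be $b_0$ times the class in (W4). By \eqref{E:four}, $M$ is positive on all one-dimensional boundary strata of $\M_{0,k}$. Since $K=\psi-2\delta$,
\[
M=K+\sum_j(b'_{a_j}-1)\psi_j+\sum_J(2-b'_{a_J})\delta_J,\qquad a_J=\sum_{j\in J}a_j.
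\]
If $b'_2<2$, this writes $M$ as $K+G$ plus a nef class, where $G$ is a boundary divisor with all coefficients in $(0,1]$.

If $b'_2\ge2$, then $b'_2<3$ and $b'_1>3$. Let $E$ be the set of $j$ for which $a_j$ has genus one. For $i\in E$, the class $3\psi_i-\sum_{j\in E\setminus i}\delta_{\{i,j\}}$ is nef. Indeed, in Kapranov's model \cite{Kap} it is the system of cubics through at most $k-1$ general points of $\bP^{k-3}$. Moving half of each of these classes into the nef part gives an expression of the same form as before.

By \cite[Theorem 1.2]{KM} and \cite[Theorem 4]{FG}, an extremal ray of $\overline{NE}(\M_{0,k})$ is spanned by a one-dimensional stratum if it is negative on $K+G'$ for some $0\le G'\le\delta$. The boundary supports an effective ample divisor. Subtracting a small multiple of it from $G$, we see that the theorem applies to any extremal ray on which $M\le0$. So there is no such ray, and $M$ is ample.

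This proves (1)$\Rightarrow$(2), even for real $\ba$. The implication (2)$\Rightarrow$(3) is clear. The last assertions of Theorem~\ref{T:main} follow from Lemmas~\ref{L:sing} and~\ref{L:perturb}(b).

\subsection{The inequalities are necessary}
Let $\cX\to\M_g(\ba)$ be as in (3). The class $L_\ba/b_0$ is the sum of the class $L_{c^0}$ of \S\ref{SS:general} and an effective separating boundary divisor. So $L_\ba$ is big, and its fixed part lies in the separating boundary. Let $L'$ be its moving part, with coefficients $b'_i$. Then $\cX\subset\cU(L')$, and $b'_i\ge\tb_i$ by Lemma~\ref{L:dead}. Fixed divisors are contracted in $\M_g(\ba)$ \cite[Lemma 1.6]{HK}.

A general smoothing of a stable curve $C$ has, after base change, a limit $C'$ that is a closed point of $\cX$. Lemma~\ref{L:sing} restricts the singularities of $C'$. By local stable reduction \cite{Has}, each non-nodal point of $C'$ corresponds to a connected subcurve of a nodal model of $C$. For $A_2$, $A_3$, $D_4$, this subcurve has genus one and one, two or three attaching points. For $A_4$ and $A_5$ it has genus two, and it is attached at a Weierstrass point or at two conjugate points. Since $\omega_{C'}$ is ample, an attaching point can lead to a part of genus zero only for a dangling $A_5$.

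Let $C$ be a general point of $\Delta_i$, with $i\le g/2$. If $C'=C$, then $\Delta_i$ is not contracted, and $b'_i=b_i$. Otherwise $i=1$ and $C'$ has a cusp, or $i=2$ and $C'$ has a dangling $A_5$. Semistability of $C'$ then gives $b'_1\le12b_0-13$ or $b'_2\le30b_0-39$, respectively. Hence $b'=\tb$.

Given $i+j+k+l=g$, attach four general pointed curves of these genera to a varying four-pointed rational curve. This gives a curve $F\subset\FM_g$, and $L'\cdot F$ is the difference of the two sides of \eqref{E:four}. Let $C$ be a general point of $F$.

Suppose that the subcurve of some singular point of $C'$ contains the rational component of $C$. If it had genus two, it would contain two elliptic tails. Its two attaching points would then be conjugate, which fails for general $C$. So it has genus one, the singularity is $D_4$, and we may assume $i=1$. Semistability gives
\[
\tb_j+\tb_k+\tb_l\le12b_0-13\le\tb_1.
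\]
In particular $j,k,l\ge2$. The left side of \eqref{E:four} is then at least $6$, and each term on the right is less than $2$. So \eqref{E:four} holds.

Otherwise $C'$ retains the four-pointed rational component. It differs from $C$ only in that some tails of genus one or two are replaced by cusps or dangling $A_5$ points, or by their atoms. For each of these, $\chi\le0$ by semistability and $\chi\ge0$ by the definition of $\tb$. So $C$ and $C'$ have a common degeneration, reached with weight zero from both. Therefore $C$ is semistable for $L'$ and has the same image as $C'$.

The closed points $C'$ vary with the cross-ratio. So the sections of $L'$ define a nonconstant map on $F$, and $L'\cdot F>0$. This proves (3)$\Rightarrow$(1) and completes the proof of Theorem~\ref{T:main}.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{C:cube}]
If all $b_i<4/3$, then $\tb_2=b_2$. The left side of \eqref{E:four} is at least $4$. The right side does not involve $\tb_1$, so it is less than $4$. For the second assertion use the partition $1+1+1+(g-3)$, for which \eqref{E:four} reads $4>3b_2$.
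\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:tac}]
Assume the inequalities. Since $b_2<2$, we have $b_0<27/20$, so Theorem~\ref{T:main} applies. For $\tilde c$, every $A_4$ and every $D_4$ has $\chi>0$. An $A_5$ deforms to an $A_4$. So only nodes, cusps and tacnodes occur.

Conversely, suppose $L_\ba$ is modular and only these singularities occur. Let $C$ consist of a smooth genus two curve attached at a Weierstrass point to a smooth curve, or of an elliptic curve attached to smooth curves of genera $i,j,k\ge2$. Then $C$ is not a stable reduction of a cuspidal or tacnodal curve. So $C$ is a closed point of $\cU_g(L_\ba)$, and its degeneration to an atom has positive weight. This gives the two additional inequalities. The first puts $\ba$ in the range of Theorem~\ref{T:main}, which gives \eqref{E:four}.

For the last assertion, a $\Gm$-action on a semistable curve is a product of actions on cuspidal tails and rosaries; compare \cite[\S8]{HH2}. Each factor has weight zero for $L_\ba$. Up to sign, a cuspidal tail has weight $b_1+13-12b_0$. Consider an open rosary with $m$ tacnodes. If it lies between separating nodes of types $i$ and $i+m$, its weight is $b_i+b_{i+m}+13-12b_0$ for odd $m$, and $b_i-b_{i+m}$ for even $m$. If it lies between non-separating nodes, its weight is $13-10b_0$ or $0$. A closed rosary has weight $0$.

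Hence a class $M$ parallel to the cell of $\ba$ has weight zero on all stabilizers in $\cX=\cU_g(L_\ba)$. It descends to the moduli space, so $\cX^M=\cX$. Lemma~\ref{L:perturb}(b) finishes the proof.
\end{proof}

\end{document}
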